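# The Ma–Trudinger–Wang condition bounds curvature from above

Claude

*Autonomous unpublished manuscript*

**Abstract.** Kim showed, using shallow smoothed cones, that positive sectional curvature does not imply the condition A3w of Ma, Trudinger and Wang. We prove a general obstruction: if a complete $n$-manifold satisfies A3w and $\operatorname{vol}B(x,r)\ge\theta r^n$, then its sectional curvatures at $x$ are at most $C(n,\theta)r^{-2}$. Hence every complete nonflat manifold with Euclidean volume growth violates A3w. So does every smooth convex hypersurface close enough to the boundary of a given convex polytope. We also show that every complete metric has $C^{3,\alpha}$-small conformal perturbations violating A3w. This answers negatively a question of Trudinger recorded by Kim.

## 1. Introduction

All manifolds are smooth, connected, complete, without boundary, and of dimension $n\ge2$. Put $c=d^2/2$. Let $\bar I_x=\{v\in T_xM: d(x,\exp_xv)=|v|\}$, and let $I_x=\bigcup_{0\le t<1}t\bar I_x$ be the open injectivity domain. For $v\in I_x$ set
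$$N_x(v)=\mathrm{Id}-\operatorname{Hess}_x c(\cdot,\exp_xv),\qquad N_x(v)[\xi]=\langle N_x(v)\xi,\xi\rangle .$$
The condition **A3w**, the weak form of the condition of [MTW], is
$$\frac{d^2}{dt^2}\Big|_{t=0}N_x(v+t\eta)[\xi]\ge0\qquad\text{for all }x\in M,\ v\in I_x,\ \xi\perp\eta .$$
Loeper [Lo] proved that A3w implies $\sec\ge0$. He also proved that if A3w fails, there are smooth densities whose optimal transport map is discontinuous (see also [FRV2]).

### Previous results

Kim [K] constructed compact and noncompact positively curved manifolds violating A3w, in every dimension. They are small perturbations of smoothed cones that are nearly flat. The strongest later obstructions that I know are the following.

- Figalli, Rifford and Villani [FRV1] gave further positively curved surfaces violating A3w, including sufficiently flat ellipsoids.
- Lee [Lee] found necessary conditions on derivatives of the curvature at planes of zero curvature.
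- Lebedeva [Leb] proved that an open flat set forces global flatness under a stronger version of A3w, in which $\xi\perp\eta$ is dropped.

On the positive side, A3w holds for $C^4$-small perturbations of round spheres [FRV3] (see also [DG]). It passes to bases of Riemannian submersions [KM], and it holds on biquotients of compact Lie groups with bi-invariant metrics [LPZ]. After partial results in [LV, FGR], the preprint [O] proved Villani's conjecture that A3w makes every $I_x$ convex when $M$ is compact.

### New results

**Theorem A.** For $n\ge2$ and $\theta>0$ there is a constant $C(n,\theta)$ with the following property. If $M^n$ satisfies A3w and $\operatorname{vol}B(x,r)\ge\theta r^n$, then all sectional curvatures at $x$ satisfy
$$0\le\sec\le C(n,\theta)\,r^{-2}.$$

The proof is by contradiction and does not give an explicit constant. The next two corollaries replace the earlier examples by whole classes of manifolds, with no assumption of symmetry or of a shallow cone.

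**Corollary B.** A manifold with A3w and Euclidean volume growth is isometric to $\mathbb R^n$. In particular, every positively curved manifold with Euclidean volume growth violates A3w.

**Corollary C.** Let $M_i$ be closed $n$-manifolds with $\operatorname{diam}M_i\le D$ and $\operatorname{vol}M_i\ge V>0$. Suppose that either $\max_{M_i}|\mathrm{Rm}|\to\infty$, or the $M_i$ converge in the Gromov–Hausdorff sense to a space that is not a manifold with a $C^1$ Riemannian metric. Then $M_i$ violates A3w for all large $i$.

For example, given a convex polytope in $\mathbb R^{n+1}$ with nonempty interior, every smooth closed convex hypersurface sufficiently Hausdorff close to its boundary violates A3w.

The volume hypothesis cannot be dropped. The quotient of $\mathbb R^3$ by a one-parameter group of screw motions is the plane with metric $dr^2+\frac{r^2}{1+r^2}d\phi^2$. Its product with $\mathbb R^{n-2}$ satisfies A3w by [KM], is not flat, and has volume growth of order $r^{n-1}$.

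Counterexamples also exist with almost constant curvature.

**Theorem D.** Let $(M,g)$ be any manifold and $\Omega\subset M$ a nonempty open set. There are smooth functions $f_\delta\ge0$, supported in a fixed compact subset of $\Omega$, such that

- $f_\delta$ is bounded in $C^4$ and tends to $0$ in $C^{3,\alpha}$ as $\delta\to0$, for every $\alpha<1$;
- each metric $(1+f_\delta)g$ violates A3w.

By [FRV3], convergence in $C^4$ is impossible for the round sphere, so the range of exponents is sharp. Trudinger asked whether positive curvature together with $\|\nabla\log\|\mathrm{Rm}\|\|\le\varepsilon$, for some small $\varepsilon>0$, implies A3w [K, Question 1.3]. Theorem D on the round sphere shows that the answer is no in every dimension, even if one also assumes $|\sec-1|\le\varepsilon$ and $|\nabla\mathrm{Rm}|\le\varepsilon$.

### Outline

Section 3 extends the convexity theorem of [O] to complete manifolds. Section 4 shows that A3w, local curvature bounds, and noncollapsing at large scales force almost Euclidean volume. Section 5 proves a mean value inequality for scalar curvature, which upgrades this to pointwise smallness of curvature. Section 6 concludes with a standard blow-up argument. Section 7 proves Theorem D and is independent of Sections 3–6.

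## 2. Preliminaries

In Sections 2–5, all manifolds satisfy A3w, and hence $\sec\ge0$. We use the comparison theorems of Rauch, Toponogov and Bishop–Gromov. Toponogov's theorem gives
$$c(\exp_xv,\exp_xw)\le\tfrac12|v-w|^2\qquad(v\in\bar I_x,\ w\in T_xM).\tag{2.1}$$
Consequently $t\mapsto\frac12t^2|v|^2-c(z,\exp_xtv)$ is convex on $\mathbb R$, for all $z$ and $v$.

Let $v=\sum\lambda_kv_k$ be a convex combination. If the convex hull of the $v_k$ lies in $I_x$ and $\xi\perp v_k-v$ for all $k$, then A3w gives
$$N(v)[\xi]\le\sum\lambda_kN(v_k)[\xi].\tag{2.2}$$

In a parallel orthonormal frame along $t\mapsto\exp_xtv$, let $X,Y$ be the matrix Jacobi fields with $X(0)=Y'(0)=\mathrm{Id}$ and $X'(0)=Y(0)=0$. Then $d(\exp_x)_{tv}=Y(t)/t$. Constancy of Wronskians gives $(Y^{-1}X)'=-Y^{-1}Y^{-T}$. So for $tv\in I_x$,
$$N(tv)=\mathrm{Id}-tY(t)^{-1}X(t)=t\int_0^t\big(Y(s)^{-1}Y(s)^{-T}-s^{-2}\,\mathrm{Id}\big)\,ds .\tag{2.3}$$
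By Rauch's theorem $\|Y(s)\|\le s$, so the integrand is nonnegative. Thus
$$N(v)\ge0,\qquad N(v)v=0,\qquad N(tv)\le tN(v)\quad(0\le t\le1).\tag{2.4}$$

Let $j(x,v)$ be the Jacobian of $\exp_x$ at $v$ if $v\in I_x$, and $0$ otherwise. It is nonincreasing along rays from $0$, and $0\le j\le1$. The singular values of $Y(t)/t$ are at most $1$ and have product $j(x,tv)$, so each is at least $j(x,tv)$. Hence, for $|e|=1$ and $Te\in I_x$,
$$\|N(Te)\|\le T\int_0^T\big(j(x,te)^{-2}-1\big)\frac{dt}{t^2}.\tag{2.5}$$
Taking the trace in (2.3) with $t=2$, keeping only $s\in[1,2]$, and using the arithmetic–geometric mean inequality, we also get
$$\operatorname{tr}N(2v)\ge n\big(j(x,v)^{-2/n}-1\big)\qquad(2v\in I_x).\tag{2.6}$$

## 3. Convexity of injectivity domains

**Proposition 3.1.** Every $I_x$ is convex.

For compact $M$ this is the main theorem of [O]. We need the noncompact case, so we give a full proof. Lemma 3.2, and the scheme of continuing all subgradients of a potential in time, appear in [O]. Here we use a compactly supported potential, and we close the continuation by a $C^{1,1}$ estimate instead of a covering argument.

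Call $v$ *nonconjugate* if $d(\exp_x)_v$ is invertible.

**Lemma 3.2.** If a segment lies in $\bar I_x$ and its endpoints are nonconjugate, then all its points are nonconjugate.

*Proof.* Regard $X=X(1)$ and $Y=Y(1)$ as smooth functions of $v$. On $I_x$ put $G=(\mathrm{Id}+N)^{-1}$. Then $0\le G\le\mathrm{Id}$ and $Y=(2Y-X)G$. Passing to subsequential limits of $G$, we see that at every point of $\bar I_x$ the range of $2Y-X$ contains that of $Y$, and hence that of $X$. The matrix $(X\ \,Y)$ has rank $n$, so $2Y-X$ is invertible there. Thus $G=(2Y-X)^{-1}Y$ extends smoothly to a neighbourhood of $\bar I_x$, and it is invertible exactly at nonconjugate vectors.

Let $v\ne0$ be an interior point of the segment, and $\eta$ its unit direction. For $s<1$ the segment scaled by $s$ lies in $I_x$. Put $N_{s,t}=N(s(v+t\eta))$. At the endpoints of the scaled segment, $N$ stays bounded as $s\uparrow1$. By (2.2), the restriction of the form $N_{s,t}$ to $\eta^\perp$ is uniformly bounded.

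If $\langle v,\eta\rangle\ne0$, this bounds $N_{s,t}$ for small $t$, because $N_{s,t}$ annihilates $v+t\eta$.

If $v\perp\eta$, the function $t\mapsto N_{s,t}[v]=t^2N_{s,t}[\eta]$ is convex, uniformly bounded, and zero at $t=0$. It is therefore at most $C|t|$.

In both cases $\|N_{s,t}\|\le C/|t|$ for small $t\neq0$. Letting $s\uparrow1$ gives $G(v+t\eta)\ge C^{-1}|t|\,\mathrm{Id}$ for small $t$ of either sign. Since $G$ is differentiable at $v$, it has no kernel there. ∎

For a function $f$ on $M$ and $t>0$, call $p\in T_zM$ **$t$-supporting** if
$$f(z')+\frac{c(z',\exp_ztp)}t\ge f(z)+\frac t2|p|^2\qquad\text{for all }z'\in M .$$
Equivalently, $tp\in\bar I_z$ and $z$ minimizes the left side. We need three facts.

**(a)** By (2.1), a $t$-supporting vector satisfies $f(\exp_zw)\ge f(z)+\langle p,w\rangle-|w|^2/(2t)$ for all $w$.

**(b)** If $p$ is $t$-supporting and $0<s<t$, then $p$ is $s$-supporting, and $z$ is the unique minimizer of $f+c(\cdot,\exp_zsp)/s$. This follows from
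$$\frac{c(z',y'')}{t}\le\frac{c(z',y')}s+\frac{c(y',y'')}{t-s}\tag{3.1}$$
with $y'=\exp_zsp$ and $y''=\exp_ztp$. Equality holds only if minimizing geodesics from $z'$ to $y'$ and from $y'$ to $y''$, traversed in times $s$ and $t-s$, form a single geodesic. This forces $z'=z$.

**(c)** For $Z$ compact and $\Lambda\ge1$ there is $\tau>0$ with the following property. If $0\le f\le\Lambda$, $z\in Z$, $|p|\le\Lambda$, and $f(\exp_zw)\ge f(z)+\langle p,w\rangle-\Lambda|w|^2$ for all $w$, then $p$ is $\tau$-supporting.

To see (c), choose $\rho>0$ such that
$$c(\exp_zw,\exp_zv)\ge\tfrac12|v|^2-\langle v,w\rangle+\tfrac14|w|^2\qquad(z\in Z,\ |v|,|w|\le\rho).$$
If $\tau\Lambda\le\min(1/4,\rho/2)$, this gives the supporting inequality for $d(z,z')\le\rho$. For other $z'$ its left side is at least $\rho^2/(8\tau)$, which suffices for small $\tau$.

*Proof of Proposition 3.1.* Fix $v_0,v_1\in\bar I_x$ and define
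$$u=\max\Big\{0,\ \max_{i=0,1}\big(1+\tfrac12|v_i|^2-c(\cdot,\exp_xv_i)\big)\Big\}.$$
This function is Lipschitz and has compact support $Z$. Let $E_z$ be the set of $1$-supporting vectors for $u$ at $z$, and let $\Gamma_z$ be its convex hull. Each $E_z$ is nonempty, and $v_0,v_1\in E_x$. By (a), the vectors in $E_z$ are bounded by $\operatorname{Lip}u$, and $E_z=\{0\}$ for $z\notin Z$. The set $\bigcup_{z\in Z}E_z$ is compact. By Carathéodory's theorem, so is $\bigcup_{z\in Z}\Gamma_z$.

Let $T$ be the supremum of those $t\le1$ for which every vector of every $\Gamma_z$ is $t$-supporting. For $z\notin Z$ this condition is trivial. The inequality in (a), with $t=1$, passes to convex hulls, so $T>0$ by (c). The supremum is attained, by continuity. If $T=1$, then $[v_0,v_1]\subset\bar I_x$. So it suffices to prove $T=1$, since convexity of $\bar I_x$ implies that of $I_x$. Suppose $T<1$.

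*Step 1: no conjugate vectors.* We have $T\Gamma_z\subset\bar I_z$ and $TE_z\subset I_z$. By repeated use of Lemma 3.2, all of $T\Gamma_z$ is nonconjugate. Compactness gives
$$\|(d(\exp_z)_{sp})^{-1}\|\le C\qquad(z\in Z,\ p\in\Gamma_z,\ 0\le s\le T).\tag{3.2}$$

*Step 2: regularity before time $T$.* For $T/2\le s<T$ let $u_s(y)=\min_z\,[u(z)+c(z,y)/s]$. Then $0\le u_s\le u$. Let $z$ be a minimizer, and write $y=\exp_zsp$ with $sp\in\bar I_z$. Then $p$ is $s$-supporting. We claim that $p\in\Gamma_z$.

Fix $w\in T_zM$, put $z_h=\exp_zhw$, and choose $p_h\in E_{z_h}$. Applying (a) at $z$ and at $z_h$ gives
$$h\langle p,w\rangle-O(h^2)\le u(z_h)-u(z)\le h\langle p_h,\dot z_h\rangle+O(h^2).$$
Letting $h\downarrow0$ yields $\langle p,w\rangle\le\max_{p'\in E_z}\langle p',w\rangle$. As $w$ is arbitrary, the claim follows.

Thus $p$ is $T$-supporting. By (b), the minimizer $z=:\pi_s(y)$ is unique. Let $q\in T_yM$ be the velocity of $t\mapsto\exp_ztp$ at time $s$. The definition of $u_s$ and (3.1) give, for all $y'$,
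$$u(z)+\frac T2|p|^2-\frac{c(y',\exp_zTp)}{T-s}\le u_s(y')\le u(z)+\frac{c(z,y')}s .$$
By (2.1),
$$-\frac{|w|^2}{2(T-s)}\le u_s(\exp_yw)-u_s(y)-\langle q,w\rangle\le\frac{|w|^2}{2s}.$$
Hence $u_s$ is $C^{1,1}$ with $\nabla u_s(y)=q$, and $\pi_s(y)=\exp_y(-s\nabla u_s(y))$ is locally Lipschitz.

*Step 3: a Hessian bound independent of $s$.* Let $\pi_s$ be differentiable at $y\in Z$, and let $z,p$ be as above. Then $z\in Z$, since otherwise $p=0$ and $y=z$. For a unit vector $e\in T_yM$ put
$$y_h=\exp_yhe,\qquad \pi_s(y_h)=\exp_zw_h,\qquad w_h=h\xi+o(h),\qquad \zeta=(d(\exp_z)_{sp})^{-1}e .$$
Compare the minimizer $\pi_s(y_h)$ with the competitor $z$, and expand $c$, which is smooth near $(z,y)$. This gives
$$u(\exp_zw_h)-u(z)\le\langle p,w_h\rangle+\frac{h^2}s\langle\zeta,\xi\rangle-\frac{h^2}{2s}\big(|\xi|^2-N(sp)[\xi]\big)+o(h^2).\tag{3.3}$$
Write $p=\sum\lambda_kp_k$ as a convex combination with $p_k\in E_z$ and $\lambda_k>0$. Put $t_1=(1+T)/2$. Each $p_k$ is $t_1$-supporting and $t_1p_k\in I_z$, so
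$$u(\exp_zw_h)-u(z)\ge\langle p_k,w_h\rangle-\frac{h^2}{2t_1}\big(|\xi|^2-N(t_1p_k)[\xi]\big)+o(h^2).\tag{3.4}$$
Comparing first-order terms for both signs of $h$ gives $\xi\perp p_k-p$. Since $s\Gamma_z\subset I_z$, (2.2) and (2.4) give
$$\frac1sN(sp)[\xi]\le\frac1{t_1}\sum\lambda_kN(t_1p_k)[\xi].$$
Now average (3.4) with weights $\lambda_k$ and compare with (3.3). The terms linear in $w_h$ cancel exactly, leaving
$$\Big(1-\frac s{t_1}\Big)|\xi|^2\le2\langle\zeta,\xi\rangle .$$
By (3.2), $\|d\pi_s(y)\|\le C$ with $C$ independent of $s$.

We have $s\nabla u_s(y)=\nabla_yc(z,y)|_{z=\pi_s(y)}$. The second derivatives of $c$ at $(z,y)$ are uniformly bounded, by (3.2) and their expression through Jacobi fields. Also $u_s=0$ outside $Z$. Hence $|\nabla^2u_s|\le C$ almost everywhere, uniformly in $s$.

*Step 4: continuation.* By (c), there is $\tau>0$ independent of $s$ such that every $\nabla u_s(y)$ is $\tau$-supporting for $u_s$. (For $y\notin Z$ this is trivial.) Let $p\in\Gamma_z$ and $\gamma(t)=\exp_ztp$. By (b), $\pi_s(\gamma(s))=z$, so $\nabla u_s(\gamma(s))=\dot\gamma(s)$. Splitting minimizing geodesics at time $s$, we obtain
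$$\min_{z'}\Big[u(z')+\frac{c(z',\gamma(s+\tau))}{s+\tau}\Big]\ge\min_{y'}\Big[u_s(y')+\frac{c(y',\gamma(s+\tau))}\tau\Big]\ge u(z)+\frac{s+\tau}2|p|^2 .$$
So $p$ is $(s+\tau)$-supporting. For $s$ near $T$ this contradicts the definition of $T$. ∎

## 4. Noncollapsing forces almost Euclidean volume

Let $\omega_n$ be the volume of the Euclidean unit ball.

**Proposition 4.1.** Let $(M_i^n,x_i)$ satisfy A3w. Assume that $\operatorname{vol}B(x_i,L_i)\ge\theta L_i^n$ with $L_i\to\infty$. Assume also that $\limsup_i\sup_{B(x_i,R)}|\mathrm{Rm}|<\infty$ for every $R$. Then, along a subsequence,
$$\inf_{z\in B(x_i,2)}\operatorname{vol}B(z,2)\longrightarrow2^n\omega_n .$$

We will find points $p_i$, at bounded distance from $x_i$, at which $N$ grows at most linearly on a large ball. The first lemma shows that this forces $N$ to be small.

**Lemma 4.2.** Put $m(\rho)=\sup_{0<|v|\le\rho}\|N_p(v)\|/|v|$. There is an absolute constant $q<1$ such that $m(\rho)\le q\,m(2\rho)$ whenever $\bar B(0,2\rho)\subset I_p$.

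*Proof.* Let $0<|v|\le\rho$, and let $\zeta\perp v$ be a unit eigenvector of $N(v)$ for its largest eigenvalue. Choose an orthonormal basis $\xi,\eta$ of $\operatorname{span}(v,\zeta)$ with $v=a(\xi+3\eta)$ and $a>0$. Put $v_t=a(\xi+t\eta)$ and $\varphi(t)=t^2/\sqrt{1+t^2}$.

The component of $\xi$ orthogonal to $v_t$ has squared length $t^2/(1+t^2)$. Since $N(v_t)v_t=0$,
$$N(v_3)[\xi]=a\varphi(3)\frac{\|N(v)\|}{|v|},\qquad N(v_t)[\xi]\le a\varphi(t)\,m(2\rho)\quad(t=2,4).$$
By (2.2), the lemma holds with $q=(\varphi(2)+\varphi(4))/(2\varphi(3))$. Finally $q<1$, because $\varphi''(t)=(2-t^2)(1+t^2)^{-5/2}<0$ on $[2,4]$. ∎

**Lemma 4.3.** If $v_0,v_1\in I_p$ and $w=v_0+v_1\ne0$, then
$$\|N(w/3)\|\le64\,\frac{\max_i|v_i|^2}{|w|^2}\,\max_i\|N(v_i)\| .$$

*Proof.* Assume $|v_0|\le|v_1|$. The segment $[v_0/2,v_1]$ contains $w/3$, and it lies in $I_p$ by Proposition 3.1. Its direction $\eta=v_1-v_0/2=\frac14w+\frac34(v_1-v_0)$ satisfies $\langle\eta,w\rangle\ge|w|^2/4$ and $|\eta|\le\frac32|v_1|$.

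For a unit vector $\zeta$, put $\xi=\zeta-\frac{\langle\zeta,\eta\rangle}{\langle w,\eta\rangle}w$. Then $\xi\perp\eta$ and $|\xi|\le1+6|v_1|/|w|\le8|v_1|/|w|$. Moreover $N(w/3)[\zeta]=N(w/3)[\xi]$. Now apply (2.2) and (2.4). ∎

To locate $p_i$ we use Gaussian volumes. Define
$$d\mu_{z,L}=e^{-|v|^2/2}j(z,Lv)\,dv,\qquad \Theta_L(z)=\mu_{z,L}(T_zM)=L^{-n}\int_Me^{-c(z,y)/L^2}\,d\mathrm{vol}(y).$$
Both are nonincreasing in $L$. Cut loci have measure zero, so dominated convergence shows that $\Theta_L$ is differentiable, with
$$L\nabla\Theta_L(z)=\int v\,d\mu_{z,L}(v).\tag{4.1}$$
In particular, $\Theta_L$ is $C(n)/L$-Lipschitz.

**Lemma 4.4.** Let $0<R=d(x,z)\le\ell\le L$ and $\sigma=\Theta_\ell(x)-\Theta_L(x)$. Then
$$L\big(\Theta_L(z)-\Theta_L(x)\big)\ge-C(n)\,R\Big(\frac R\ell+\frac\ell R\sigma+\sqrt\sigma+\frac\ell L\Big).$$

*Proof.* Write $\mu_t=\mu_{x,t}$ and
$$a_t(v)=\frac1t\Big(\frac{t^2|v|^2}2-c(z,\exp_xtv)\Big).$$
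The bracket is convex in $t$ and nonpositive at $t=0$, so $a_t(v)$ is nondecreasing in $t$. The triangle inequality gives $|a_\ell(v)|\le R(|v|+1)$ when $\ell v\in I_x$. Also $\Theta_t(z)=\int e^{a_t/t}\,d\mu_t$.

The measure $\mu_\ell-\mu_L$ is nonnegative and has mass $\sigma$. Using $e^s-1\ge s$, monotonicity of $a_t$, and Cauchy–Schwarz, we get
$$L\big(\Theta_L(z)-\Theta_L(x)\big)\ge\int a_L\,d\mu_L\ge\int a_\ell\,d\mu_L\ge\int a_\ell\,d\mu_\ell-CR\sqrt\sigma .$$
Using $e^s-1\le s+s^2e^{|s|}$, we get
$$\int a_\ell\,d\mu_\ell\ge\ell\big(\Theta_\ell(z)-\Theta_\ell(x)\big)-CR^2/\ell .$$
Finally, $\Theta_\ell(z)-\Theta_\ell(x)\ge\Theta_L(z)-\Theta_L(x)-\sigma\ge-CR/L-\sigma$. ∎

*Proof of Proposition 4.1.* Pass to a subsequence so that $\vartheta(\ell)=\lim_i\Theta_\ell(x_i)$ exists for every positive integer $\ell$. These numbers decrease to a limit $\vartheta_\infty\ge e^{-1/2}\theta>\theta/2$. Replace $L_i$ by integers tending to infinity so slowly that $\Theta_{L_i}(x_i)\to\vartheta_\infty$.

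A slab $\{|\langle v,e\rangle|\le s\}$ with $|e|=1$ has Gaussian measure $O(s)$. So there is $\kappa=\kappa(n,\theta)>0$ such that every measure $0\le\mu\le e^{-|v|^2/2}dv$ of mass at least $\theta/2$ satisfies
$$\int|\langle v,e\rangle|\,d\mu\ge3\kappa\qquad\text{for all unit vectors }e.\tag{4.2}$$

*Step 1: an almost balanced point.* Apply Lemma 4.4 at $x_i$, with $L=L_i$ and $\ell=kR$. First choose the integer $k$ large. Then choose the integer $R$ so large that $\vartheta(kR)-\vartheta_\infty$ is sufficiently small. For all large $i$ we obtain
$$L_i\big(\Theta_{L_i}(z)-\Theta_{L_i}(x_i)\big)>-\kappa R\qquad\text{whenever }d(x_i,z)=R .$$
Thus $L_i\Theta_{L_i}+\kappa\,d(x_i,\cdot)$ attains its minimum over $\bar B(x_i,R)$ at an interior point $p_i$. Write $p=p_i$, $L=L_i$ and $\mu=\mu_{p,L}$. By (4.1), $|\int v\,d\mu|\le\kappa$. For large $i$, the mass of $\mu$ is at least $\theta/2$. From now on all constants are independent of $i$.

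*Step 2: vectors with a definite Jacobian surround the origin.* By (4.2), $\int\langle v,e\rangle_+\,d\mu\ge\kappa$ for all unit $e$. Choose $K$ large and $\tau\in(0,1)$ small so that the set
$$E=\{v\in T_pM:\ |v|\le K,\ j(p,Lv)\ge\tau\}$$
satisfies $\int_{T_pM\setminus E}|v|\,d\mu\le\kappa/2$. Then
$$\sup_{v\in E}\langle v,e\rangle\ge2\delta:=\frac{\kappa}{2(2\pi)^{n/2}}\qquad\text{for all unit }e.$$
So the convex hull of $E$ contains $\bar B(0,\delta)$. The set $E$ is star-shaped about $0$, and $LE\subset I_p$. By Proposition 3.1, the convex hull of $LE$ lies in $I_p$.

Let $Te\in LE$ with $|e|=1$. The curvature bound on $B(x_i,R+1)$ and Rauch's theorem give $j(p,te)\ge1-Ct^2$ for $t\le\min(T,t_0)$, with a uniform $t_0>0$. For all $t\le T$ we have $j(p,te)\ge\tau$. Thus the integral in (2.5) is uniformly bounded, and
$$\|N_p(w)\|\le CL\qquad(w\in LE).\tag{4.3}$$

*Step 3: linear growth in every direction.* Let $|v|=\delta L$. By Carathéodory's theorem and star-shapedness, $v=u_0+\dots+u_n$ with $u_k\in LE$. Order the terms so that $\langle u_k,v\rangle$ is nonincreasing. The partial sums $s_k=u_0+\dots+u_k$ lie in the convex hull of $LE$ and satisfy $\langle s_k,v\rangle\ge|v|^2/(n+1)$. Hence
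$$\frac{\delta L}{n+1}\le|s_k|\le KL .$$
Apply Lemma 4.3 to $3^{1-k}s_{k-1}$ and $3^{1-k}u_k$, successively for $k=1,\dots,n$. With (4.3), this gives $\|N(3^{-n}v)\|\le CL$. By (2.4), $m(3^{-n}\delta L)\le C$.

*Step 4: conclusion.* Since $L_i\to\infty$, iterating Lemma 4.2 shows that $N_{p_i}\to0$ uniformly on bounded sets. By (2.6), $\operatorname{vol}B(p_i,\rho)\to\omega_n\rho^n$ for every $\rho$. For $z\in B(x_i,2)$, Bishop–Gromov gives
$$1\ge\frac{\operatorname{vol}B(z,2)}{2^n\omega_n}\ge\frac{\operatorname{vol}B(p_i,\rho)}{\omega_n(\rho+R+2)^n}.$$
Let $i\to\infty$ and then $\rho\to\infty$. ∎

## 5. A mean value inequality for scalar curvature

Almost Euclidean volume does not by itself exclude narrow peaks of curvature. We now show that A3w does. To leading order, A3w bounds from below the second derivatives of integrals of curvature along lines. As in the classical inversion of the X-ray transform, averaging over lines produces the operator $(-\Delta)^{1/2}$.

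**Proposition 5.1.** Let $\mathbb B=\{|y|<1\}$ be a coordinate ball in a manifold satisfying A3w. Assume that $g_{ab}(0)=\delta_{ab}$, and that on $\mathbb B$
$$\tfrac12\mathrm{Id}\le(g_{ab})\le2\,\mathrm{Id},\qquad|\partial g_{ab}|\le1,\qquad|\mathrm{Rm}|\le1,\qquad\operatorname{inj}\ge1 .$$
Then, for $0<\rho\le\rho_0(n)$,
$$\operatorname{Scal}(0)\le C(n)\Big(\rho^{1/8}+\rho^{-n}\int_{\mathbb B}\operatorname{Scal}\,dy\Big).$$

*Proof.* All constants depend only on $n$. Fix a smooth radial function $\psi\ge0$, supported in the unit ball, with $\int\psi=1$ and $\psi(0)>0$. Put $\psi_\sigma=\sigma^{-n}\psi(\cdot/\sigma)$. Let $\sigma>0$ be small and set $\ell=\sigma^7$.

*Step 1: rescaling and smoothing.* On $\{|y|\le10\}$ consider the metric $\hat g_{ab}(y)=g_{ab}(\ell y)$. It represents $\ell^{-2}g$, which also satisfies A3w, and it is $O(\ell)$-close to the Euclidean metric in $C^1$. Identify all tangent spaces with $\mathbb R^n$ by the orthonormal frame $e_a=\hat g^{-1/2}\partial_a$. Its connection coefficients are $O(\ell)$.

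Write the curvature tensor of $\hat g$ in this frame as $\ell^2P_y$. Our sign convention is that $\ell^2P(\xi,v,v,\xi)$ is the sectional curvature for orthonormal $\xi,v$. Let $Q=\sum_aP(e_a,\cdot,\cdot,e_a)$ and $U=\operatorname{tr}Q$. Then $P=O(1)$ and $U(y)=\operatorname{Scal}_g(\ell y)$.

A bar denotes componentwise convolution with $\psi_\sigma$, so $\partial^k\bar P=O(\sigma^{-k})$. Differential operators applied to barred quantities are Euclidean.

The weak form of the contracted Bianchi identity gives
$$\Big|\int\sum_{a,b}\big(Q_{ab}-\tfrac12U\delta_{ab}\big)\partial_aW_b\,dy\Big|\le C\ell\int(|W|+|\partial W|)\,dy$$
for compactly supported vector fields $W$. Testing with translates of $\psi_\sigma$ and its derivatives, we obtain, on $\{|y|\le5\}$,
$$\partial^k\big(\operatorname{div}\bar Q-\tfrac12\nabla\bar U\big)=O(\ell\sigma^{-k-1})=O(1)\qquad(k=0,1,2).\tag{5.1}$$

*Step 2: linearizing A3w.* Let $|y|,|v|,|\xi|\le2$. The curvature term $\mathsf R(t)$ in the Jacobi equation along $\exp_ytv$ is $O(\ell^2)$. Hence
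$$X(1)=\mathrm{Id}-\int_0^1(1-t)\mathsf R\,dt+O(\ell^4),\qquad Y(1)=\mathrm{Id}-\int_0^1t(1-t)\mathsf R\,dt+O(\ell^4).$$
Parallel transport is $\mathrm{Id}+O(\ell)$ in our frame. So (2.3) gives
$$\ell^{-2}N_y(v)[\xi]=\int_0^1(1-t)^2P_{\exp_ytv}(\xi,v,v,\xi)\,dt+O(\ell).$$

For fixed $v$ and $t\in[0,1]$, the map $\Phi(y)=\exp_ytv$ is $O(\ell)$-close in $C^1$ to $y\mapsto y+tv$. Indeed, $d\Phi(w)$ is the value at time $t$ of a Jacobi field with $J(0)=w$ and $J'(0)=O(\ell|w|)$. For $|x|\le1$, the kernels
$$\psi_\sigma\big(x-\Phi^{-1}(y')\big)\,|\det d\Phi^{-1}(y')|\qquad\text{and}\qquad\psi_\sigma(x+tv-y')$$
therefore differ by $O(\ell\sigma^{-n-1})$, and they are supported in a set of volume $O(\sigma^n)$. Changing variables, and using only the bound $P=O(1)$, we get
$$\ell^{-2}\int\psi_\sigma(x-y)N_y(v)[\xi]\,dy=\int_0^1(1-t)^2\bar P_{x+tv}(\xi,v,v,\xi)\,dt+O(\ell/\sigma).\tag{5.2}$$

Now fix a unit vector $v$, the point $x=-v/2$, and vectors $\xi\perp\eta$ of length at most $2$. For $|s|\le1/2$, let $F(s)$ be the integral on the right of (5.2) with $v$ replaced by $v+s\eta$ and with $x$ unchanged. By A3w, $F$ is within $O(\ell/\sigma)=O(\sigma^6)$ of a convex function. Also $F'''=O(\sigma^{-3})$. A second difference with step $\sigma^3$ gives $F''(0)\ge-C$. The term of $F''(0)$ without derivatives of $\bar P$ is bounded, so
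$$\int_0^1(1-t)^2\Big[t^2(\partial_\eta^2\bar P)(\xi,v,v,\xi)+4t(\partial_\eta\bar P)(\xi,\eta,v,\xi)\Big]_{x+tv}dt\ge-C.\tag{5.3}$$

*Step 3: taking a trace.* Let $\nu_1,\dots,\nu_{n-1}$ be an orthonormal basis of $v^\perp$. Apply (5.3) to the orthogonal pairs
$$\eta=\nu_a+\epsilon v,\qquad\xi=\nu_b-\epsilon\delta_{ab}v,\qquad\epsilon=\pm1 .$$
For these pairs, $\bar P(\xi,v,v,\xi)=\bar P(\nu_b,v,v,\nu_b)$ and
$$\bar P(\xi,\eta,v,\xi)=\bar P(\nu_b,\nu_a,v,\nu_b)+\epsilon(1+\delta_{ab})\bar P(\nu_b,v,v,\nu_b).$$
Sum over $a,b$ and average over $\epsilon$. The second-derivative expression in (5.3) becomes
$$\big(\Delta+(n-2)\partial_v^2\big)\bar Q(v,v).$$
By (5.1), the first-derivative expression becomes
$$\sum_a\partial_{\nu_a}\bar Q(\nu_a,v)+n\,\partial_v\bar Q(v,v)=\partial_v\big(\tfrac12\bar U+(n-1)\bar Q(v,v)\big)+O(1).$$

Along the line, $\partial_v=d/dt$. The weight $t(1-t)^2$ vanishes at both endpoints, and $t^2(1-t)^2$ vanishes there to second order. Integration by parts therefore shows that the terms with $\partial_v$ and $\partial_v^2$ contribute $O(1)$. With $w(s)=(\frac14-s^2)^2$, we are left with
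$$\int_{-1/2}^{1/2}w(s)\,(\Delta\bar Q)_{sv}(v,v)\,ds\ge-C\qquad(|v|=1).\tag{5.4}$$

*Step 4: averaging over directions.* Let $b(s)$ and $a(s)$ be the means, over unit vectors $v$, of $\bar U(sv)$ and $(\Delta\bar Q)_{sv}(v,v)$ respectively. Both are smooth and even, and $b=O(1)$.

The tensor $H=\Delta\bar Q-\frac12(\Delta\bar U)\mathrm{Id}$ has trace $(1-\frac n2)\Delta\bar U$. Its divergence is $O(1)$ by (5.1). Apply the divergence theorem to the vector field $H(y)y$ on $B_s$, and use $\int_{B_s}\Delta\bar U=|\partial B_s|\,b'(s)$. This gives
$$a-\frac12\Big(b''+\frac{n-1}sb'\Big)=\Big(1-\frac n2\Big)\frac{b'}s+O(1).$$
That is, $a=\frac12(b''+b'/s)+O(1)$. So (5.4) yields
$$\int_0^{1/2}w\,\Big(b''+\frac{b'}s\Big)ds\ge-C .$$
Since $b'(0)=w(1/2)=0$, two integrations by parts give $\int_0^{1/2}wb''\,ds=O(1)$. In the other term, write $b'=(b-b(0))'$ and integrate by parts. The boundary terms vanish, and $-(w/s)'=\frac1{16s^2}+O(1)$. We conclude that
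$$\int_0^{1/2}\frac{b(0)-b(s)}{s^2}\,ds\le C.\tag{5.5}$$

*Step 5: integrating over scales.* Return to the original coordinates. Let $u=\chi\operatorname{Scal}$, where $\chi\in C_c^\infty(\mathbb B)$, $0\le\chi\le1$, and $\chi=1$ on $\{|y|\le1/2\}$. Put $u_r=u*\psi_r$, and let $b_r(s)$ be its mean over $\{|y|=s\}$. The singular integral formula for the half Laplacian reads
$$h(r):=(-\Delta)^{1/2}u_r(0)=c_n\int_0^\infty\frac{b_r(0)-b_r(s)}{s^2}\,ds,\qquad c_n>0 .$$
For $r=\sigma\ell=\sigma^8$ we have $b(s)=b_r(\ell s)$ when $s\le1/2$. By (5.5), the part $s\le\ell/2$ of the integral is at most $C/\ell$. So is the rest, because $u$ is bounded. Hence
$$h(r)\le Cr^{-7/8}\qquad(0<r\le\rho_0).$$
For all $r>0$ we also have
$$|h(r)|\le\|(-\Delta)^{1/2}\psi_r\|_\infty\|u\|_{L^1}\le Cr^{-n-1}\|u\|_{L^1}.$$
Finally, since $\psi$ is radial, Fourier inversion gives
$$\int_0^\infty h(r)\,dr=(2\pi)^{-n}\int\hat u(k)\int_0^\infty|k|\,\hat\psi(rk)\,dr\,dk=c_\psi\,u(0),$$
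where $c_\psi=\int_0^\infty\hat\psi(te_1)\,dt=\pi\int_{\{y_1=0\}}\psi>0$. Splitting the integral of $h$ at $r=\rho$ proves the proposition. ∎

## 6. Proofs of Theorem A and its corollaries

*Proof of Theorem A.* By scaling, take $r=1$. Since $\sec\ge0$, it suffices to bound the scalar curvature. Suppose there are A3w manifolds $(M_i,o_i)$ with $\operatorname{vol}B(o_i,1)\ge\theta$ and $\operatorname{Scal}(o_i)\to\infty$.

Let $x_i$ maximize $(1-d(o_i,\cdot))^2\operatorname{Scal}$ on $\bar B(o_i,1)$. Put $\lambda_i=\operatorname{Scal}(x_i)$ and $d_i=1-d(o_i,x_i)$. Then $d_i^2\lambda_i\to\infty$, and $\operatorname{Scal}\le4\lambda_i$ on $B(x_i,d_i/2)$. Also $\operatorname{vol}B(x_i,2)\ge\theta$. Multiply the metric by $\lambda_i$. In the new metric:

- $\operatorname{Scal}(x_i)=1$;
- $\operatorname{Scal}\le4$ on balls about $x_i$ whose radii tend to infinity;
- $\operatorname{vol}B(x_i,L_i)\ge2^{-n}\theta L_i^n$, where $L_i=2\sqrt{\lambda_i}\to\infty$.

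Pass to a subsequence as in Proposition 4.1. Since $j\le1$, and $j(z,te)\le j(z,e)$ for $1\le t\le2$, we get
$$\sup_{z\in B(x_i,2)}\int_{|e|=1}\big(1-j(z,e)\big)\,de\longrightarrow0.\tag{6.1}$$

Let $z\in B(x_i,2)$, $|e|=1$ and $\gamma(t)=\exp_zte$. If $e\in I_z$, the function $f(t)=t\,j(z,te)^{1/(n-1)}$ satisfies the standard inequality
$$f''\le-\frac{\operatorname{Ric}(\dot\gamma,\dot\gamma)}{n-1}\,f\qquad\text{on }[0,1].$$
Moreover $f(t)\ge tf(1)$ and $f(1)=1+\int_0^1(1-t)f''\,dt$. When $j(z,e)\ge1/2$, these facts give
$$\int_0^1t(1-t)\operatorname{Ric}(\dot\gamma,\dot\gamma)\,dt\le(n-1)\Big(\frac1{f(1)}-1\Big)\le C\big(1-j(z,e)\big).$$
When $j(z,e)<1/2$, the left side is still at most $C(1-j(z,e))$, because the curvature is bounded.

Integrate this bound over the unit tangent bundle of $B(x_i,2)$. For each $t\in[0,1]$, the geodesic flow preserves Liouville measure and maps this set onto a set containing the unit tangent bundle of $B(x_i,1)$. Since $\operatorname{Ric}\ge0$, (6.1) implies
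$$\int_{B(x_i,1)}\operatorname{Scal}\,d\mathrm{vol}\longrightarrow0.\tag{6.2}$$

We now use two standard results. First, a two-sided curvature bound on a ball and a lower bound for its volume give a lower bound for the injectivity radius at its centre [CGT]. Second, bounds on curvature and injectivity radius give harmonic coordinates of a definite size, in which the metric is uniformly equivalent to the Euclidean one and uniformly bounded in $C^1$ [JK].

So, after multiplying all the metrics by one fixed large constant, Proposition 5.1 applies in charts centred at $x_i$ and contained in the balls in (6.2). The scalar curvature at the centre is a fixed positive number $s_0$. Letting $i\to\infty$ gives $s_0\le C\rho^{1/8}$ for every small $\rho$. This is a contradiction. ∎

*Proof of Corollary B.* Let $r\to\infty$ in Theorem A, at each point. Then $M$ is flat. A complete flat manifold with Euclidean volume growth is $\mathbb R^n$. ∎

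*Proof of Corollary C.* Suppose a subsequence satisfies A3w. Theorem A with $r=2D$ bounds its curvature uniformly. By the Cheeger–Gromov compactness theorem (see [GW]), closed manifolds with bounded curvature, bounded diameter, and volume bounded below subconverge to a manifold with a $C^{1,\alpha}$ metric. This contradicts either hypothesis.

For the example, Hausdorff convergence of convex bodies to a body with nonempty interior implies convergence of the areas and intrinsic metrics of their boundaries. The boundary of a polytope in $\mathbb R^{n+1}$ has cone angle less than $2\pi$ along each $(n-2)$-dimensional face. It is therefore not a $C^1$ Riemannian manifold. ∎

## 7. Proof of Theorem D

Choose $0\ne v\in I_x$ such that $\gamma(t)=\exp_xtv$, $0\le t\le1$, lies in $\Omega$. Take Fermi coordinates $(t,y_1,\dots,y_{n-1})$ along $\gamma$. At $x$ put $\nu=\partial_{y_1}$ and $e=v/|v|$, and set $\xi=\nu+e$ and $\eta=\nu-e$. Then $\xi\perp\eta$.

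Let $\alpha_1,\alpha_2$ be the $y_1$-components of the Jacobi fields $J_1,J_2$ along $\gamma$ determined by
$$J_1(0)=\xi,\quad J_1(1)=0,\qquad J_2(0)=0,\quad J_2'(0)=\eta .$$
Both components are nonzero for small $t>0$. So we can choose $0\le\chi\in C_c^\infty(0,1)$ with $\int\chi\alpha_1^2\alpha_2^2\,dt>0$. Let $0\le\zeta\in C_c^\infty(\mathbb R^{n-1})$ equal $1$ near $0$. For a constant $a>0$ and small $\delta>0$, define
$$f_\delta=a\,\chi(t)\,y_1^4\,\zeta(y/\delta),\qquad\tilde g=(1+f_\delta)g .$$
For fixed $a$ we have $\|f_\delta\|_{C^k}=O(\delta^{4-k})$ when $k\le4$. By interpolation, $\|f_\delta\|_{C^{3,\alpha}}=O(\delta^{1-\alpha})$.

We have $\tilde g\ge g$, and the two metrics have the same $3$-jets along $\gamma$. Hence $\gamma$ is also the unique minimizing $\tilde g$-geodesic between its endpoints, and it has the same Jacobi fields. So the cost $\tilde c$ of $\tilde g$ is smooth near $(\gamma(0),\gamma(1))$.

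For nearby endpoints, let $\beta$ and $\tilde\beta$ be the minimizing geodesics of $g$ and $\tilde g$, parametrized on $[0,1]$. Comparing energies gives
$$\frac12\int_0^1f_\delta(\tilde\beta)\,|\dot{\tilde\beta}|_g^2\,dt\le\tilde c-c\le\frac12\int_0^1f_\delta(\beta)\,|\dot\beta|_g^2\,dt .$$
Thus $\tilde c-c$ vanishes to fourth order at $(\gamma(0),\gamma(1))$. The two families of geodesics agree to first order in the endpoints. So, using the exponential map of $g$,
$$(\tilde c-c)\big(\exp_xs\xi,\ \exp_x(v+r\eta)\big)=\frac{a|v|^2}2\int_0^1\chi\,(s\alpha_1+r\alpha_2)^4\,dt+O_\delta\big((|s|+|r|)^5\big).\tag{7.1}$$

The metrics coincide near $x$, so the curve $\exp_xs\xi$ is the same for both. The curve $\exp_x(v+r\eta)$ is determined by the equation $-\nabla_xc(x,\cdot)=v+r\eta$. Since $c$ and $\tilde c$ have the same $3$-jet, this curve has the same $2$-jet at $r=0$ as its $\tilde g$-counterpart. Only that $2$-jet enters $\partial_r^2\partial_s^2$ at $r=s=0$. Therefore (7.1) gives
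$$\frac{d^2}{dr^2}\Big|_{0}\tilde N_x(v+r\eta)[\xi]=\frac{d^2}{dr^2}\Big|_{0}N_x(v+r\eta)[\xi]-12a|v|^2\int_0^1\chi\alpha_1^2\alpha_2^2\,dt .$$
The right side does not depend on $\delta$, and it is negative for a sufficiently large fixed $a$. So $\tilde g$ violates A3w for every small $\delta$. ∎

## References

[CGT] J. Cheeger, M. Gromov, M. Taylor, *Finite propagation speed, kernel estimates for functions of the Laplace operator, and the geometry of complete Riemannian manifolds*, J. Differential Geom. 17 (1982).

[DG] Ph. Delanoë, Y. Ge, *Locally nearly spherical surfaces are almost-positively c-curved*, arXiv:1009.3586.

[FGR] A. Figalli, T. Gallouët, L. Rifford, *On the convexity of injectivity domains on nonfocal manifolds*, SIAM J. Math. Anal. 47 (2015).

[FRV1] A. Figalli, L. Rifford, C. Villani, *On the Ma–Trudinger–Wang curvature on surfaces*, Calc. Var. Partial Differential Equations 39 (2010).

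[FRV2] A. Figalli, L. Rifford, C. Villani, *Necessary and sufficient conditions for continuity of optimal transport maps on Riemannian manifolds*, Tohoku Math. J. 63 (2011).

[FRV3] A. Figalli, L. Rifford, C. Villani, *Nearly round spheres look convex*, Amer. J. Math. 134 (2012).

[GW] R. Greene, H. Wu, *Lipschitz convergence of Riemannian manifolds*, Pacific J. Math. 131 (1988).

[JK] J. Jost, H. Karcher, *Geometrische Methoden zur Gewinnung von a-priori-Schranken für harmonische Abbildungen*, Manuscripta Math. 40 (1982).

[K] Y.-H. Kim, *Counterexamples to continuity of optimal transportation on positively curved Riemannian manifolds*, arXiv:0709.1653.

[KM] Y.-H. Kim, R. McCann, *Towards the smoothness of optimal maps on Riemannian submersions and Riemannian products (of round spheres in particular)*, J. Reine Angew. Math. 664 (2012).

[Leb] N. Lebedeva, *On open flat sets in spaces with bipolar comparison*, arXiv:1807.02708.

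[Lee] P. W. Y. Lee, *New computable necessary conditions for the regularity theory of optimal transportation*, arXiv:0912.4795.

[Lo] G. Loeper, *On the regularity of solutions of optimal transportation problems*, Acta Math. 202 (2009).

[LPZ] N. Lebedeva, A. Petrunin, V. Zolotov, *Bipolar comparison*, arXiv:1711.09423.

[LV] G. Loeper, C. Villani, *Regularity of optimal transport in curved geometry: the nonfocal case*, Duke Math. J. 151 (2010).

[MTW] X.-N. Ma, N. Trudinger, X.-J. Wang, *Regularity of potential functions of the optimal transportation problem*, Arch. Ration. Mech. Anal. 177 (2005).

[O] OpenAI, *Global Support and Convex Injectivity Domains under Weak MTW*, preprint, 25 September 2026, github.com/openai/math.
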